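\documentclass[12pt, leqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}

\newtheorem{stheorem}{Theorem}[section]
\newtheorem{sclaim}[stheorem]{Claim}
\newtheorem{scorollary}[stheorem]{Corollary}
\newtheorem{slemma}[stheorem]{Lemma}
\newtheorem{sproposition}[stheorem]{Proposition}
\newtheorem{sremark}[stheorem]{Remark}
\numberwithin{equation}{section}

\def\CC{\mathbb{C}}
\def\QQ{\mathbb{Q}}
\def\ZZ{\mathbb{Z}}
\def\GG{\mathbb{G}}
\def\cA{\mathcal A}
\def\cE{\mathcal E}
\def\cL{\mathcal L}
\def\cO{\mathcal O}
\def\cU{\mathcal U}
\def\cV{\mathcal V}
\def\cW{\mathcal W}
\def\bR{\mathbf R}
\def\bM{\mathbf M}
\def\bH{\mathbf H}
\def\bS{\mathbf S}
\def\bD{\mathbf D}
\def\wt{\widetilde}
\def\ol{\overline}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Isom}{Isom}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\GL}{GL}
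\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Bun}{Bun}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\gr}{gr}

\title[Local triviality in higher dimension]{Rigidity and local triviality for $G$-torsors in higher dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be a smooth projective complex variety and let $G$ be a reductive group. We show that two flat $G$--torsors over $X$ whose monodromy representations can be deformed into each other are locally isomorphic for the Zariski topology. As an application, consider a smooth projective scheme of arbitrary relative dimension over a henselian DVR of residue characteristic zero. A $G$--torsor which is trivial on the closed fiber becomes Zariski locally trivial after a finite extension of the base. For a fixed arithmetic scheme, the same holds at almost all primes.
\end{abstract}

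\maketitle

\section{Introduction}\label{section_intro}

This paper is about the behaviour under deformation of the Zariski local type of a $G$--torsor, over projective varieties of any dimension. If $X$ is a smooth projective complex variety, a representation $\rho: \pi_1(X(\CC)) \to G(\CC)$ defines a flat holomorphic $G$--bundle, hence an algebraic $G$--torsor $E_\rho$ over $X$. In general $E_\rho$ is locally trivial only for the \'etale topology. We prove the following rigidity theorem.

\begin{stheorem}\label{thm_main}
Let $X$ be a smooth connected projective complex variety and let $G$ be a reductive complex group. Let $\rho$, $\rho'$ lie in the same connected component of $\Hom\bigl(\pi_1(X(\CC)),G(\CC)\bigr)$. Then $E_\rho$ and $E_{\rho'}$ are locally isomorphic for the Zariski topology.
\end{stheorem}

In particular the flat $G$--torsors over $X$ define only finitely many classes in $H^1(\CC(X),G)$. Our motivation is the following relative statement.

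\begin{stheorem}\label{thm_rel}
Let $R$ be a local ring whose residue field $\kappa$ has characteristic $0$. Let $X$ be a smooth projective $R$--scheme with geometrically connected fibers and let $G$ be a reductive $R$--group scheme. Let $E$, $E'$ be $G$--torsors over $X$ and let $\phi: E_\kappa \to E'_\kappa$ be an isomorphism. Suppose that we are in one of the two following cases:

\smallskip

\noindent (I) $E_\kappa$ is numerically flat (for example, trivial);

\smallskip

\noindent (II) $E$ and $E'$ carry integrable connections relative to $R$, and $\phi$ is horizontal.

\smallskip

\noindent Then $E$ and $E'$ are Zariski locally isomorphic on every geometric fiber of $X$. If $R$ is a henselian DVR, they are Zariski locally isomorphic on $X_{R'}$ for some finite extension $R'$ of $R$.
\end{stheorem}

In positive residue characteristic we have to discard finitely many primes.

\begin{stheorem}\label{thm_arith}
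Let $A$ be a finitely generated ring, let $X$ be a smooth projective $A$--scheme with geometrically connected fibers and let $G$ be a reductive $A$--group scheme. There is an integer $N \geq 1$ with the following property. If the $A[1/N]$--algebra $R$ is a henselian DVR, every $G$--torsor over $X_R$ which is trivial on the closed fiber is Zariski locally trivial on $X_{R'}$ for some finite extension $R'$ of $R$.
\end{stheorem}

For relative curves, local triviality after base change is due to Drinfeld and Simpson \cite{DS}. Gille, Parimala and Suresh \cite[th.\ 1.1]{GPS} proved that two torsors over a relative curve which agree on the closed fiber are locally isomorphic over the henselian base itself. Their hypotheses on the group have been weakened by Bruneaux and Scavia \cite{BS}. The paper \cite{GPS} treats higher relative dimension only for tori. The methods of these works (uniformization, smoothness of the stack of torsors, smoothing of combs) belong to dimension one. Over an algebraically closed field, surfaces can be handled by means of Serre's conjecture II \cite{dJHS}.

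From dimension three on, there is no classification of torsors over function fields. What is known is the rigidity of abelian invariants, in the tradition of Suslin's theorem \cite{Su}; for the secondary classes of flat bundles see \cite{BE, Re}. This is enough when the torsors are classified by such invariants, as for $\PGL_n$. Theorem \ref{thm_main} says that the class in $H^1(\CC(X),G)$ is itself rigid, and its proof is the same for all groups, $E_8$ included. Note that families of local systems need not come from curves \cite{S5}.

For curves, the results of \cite{GPS, BS} are sharper than ours: they need no flatness assumption and no extension of $R$, and they allow groups defined over $X$. We do not know whether one can take $R'=R$ in Theorems \ref{thm_rel} and \ref{thm_arith}, nor whether one can take $N=1$.

\smallskip

The paper is organized as follows. Section \ref{section_spec} deals with the specialization of generic fibers. Section \ref{section_moduli} recalls Simpson's moduli space of Higgs torsors. It is homeomorphic to an affine variety, so a complete subvariety of a component has at most half the dimension of that component. In section \ref{section_twist} we deform a Higgs torsor by cocycles living on its spectral variety. At the generic point such a twist comes from a torus, and it is trivial by divisibility. Section \ref{section_cocycles} contains the main technical statement (Proposition \ref{prop_cocycles}): each deformation of the spectral variety produces such a cocycle, however singular that variety is. In section \ref{section_result} a dimension count shows that the twists fill up the components of the general fibers of the Hitchin map, and Theorem \ref{thm_main} follows by letting the Higgs field tend to zero. Section \ref{section_rel} treats the relative case. A topological lemma is proved in the appendix.

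Twisting by line bundles on a spectral cover goes back to Hitchin \cite{Hi}; see \cite{S3, CN} for higher dimensions. Differentiating the tautological $1$--form along the base is classical for spectral curves, see \cite{DM}.

\medskip

\noindent{\bf Conventions and Notations.}

(a) Reductive groups have connected fibers. Two torsors over an integral scheme are {\it generically isomorphic} if they are isomorphic over its function field. A {\it finite extension} of a henselian DVR is its integral closure in a finite extension of its fraction field; this is again a DVR.

\smallskip

(b) Let $X$ be a smooth projective variety of dimension $m$ over an algebraically closed field of characteristic $0$, with an ample class $\eta$. A vector bundle is {\it numerically flat} if it is slope semistable and $\mathrm{ch}_1 \cdot \eta^{m-1}=\mathrm{ch}_2 \cdot \eta^{m-2}=0$. Over $\CC$, all its rational Chern classes then vanish \cite[th.\ 2]{S1}. A $G$--torsor $E$ is numerically flat if $E \wedge^G V$ is so for one faithful representation $V$, or equivalently for all representations. Over any field of characteristic $0$ this is tested on an algebraic closure. It is an open condition in families.

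\smallskip

(c) Topological words (open, meagre, locally constant) applied to complex points refer to the classical topology, unless we say ``Zariski''. Holomorphic coherent sheaves and torsors over a projective variety are identified with algebraic ones by GAGA.

\section{Specialization of generic fibers}\label{section_spec}

We use three cases of the Grothendieck--Serre conjecture. Let $H$ be a reductive group scheme over a regular local ring $O$ with fraction field $K$. The map $H^1(O,H) \to H^1(K,H)$

\smallskip

(GS1) is injective if $O$ is a DVR \cite{Ni, Gu};

(GS2) is injective if $O$ contains an infinite field \cite{FP};

(GS3) has trivial kernel if $O$ is a local ring of a smooth scheme over a DVR over which $H$ is defined (\cite{GL}, see also \cite{Li}).

\smallskip

The next two lemmas follow a method of Gabber, which is developed in \cite{RS}.

\begin{slemma}\label{lem_spec}
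Let $S$ be a noetherian scheme, $X$ a smooth projective $S$--scheme with geometrically connected fibers and $G$ a reductive $S$--group scheme. Let $E$, $E'$ be $G$--torsors over $X$. For $s \in S$ consider the condition that $E$ and $E'$ are generically isomorphic on $X_\Omega$, where $\Omega$ is an algebraically closed extension of $\kappa(s)$. This condition does not depend on $\Omega$, and it is stable under specialization of $s$.
\end{slemma}

\begin{proof}
Put $k=\ol{\kappa(s)} \subset \Omega$. A generic isomorphism over $\Omega$ is defined on a nonempty open subset of $X_B$, for a finitely generated $k$--algebra $B \subset \Omega$. This open subset meets the fiber over some $k$--point of $B$, whence the first assertion.

The isomorphism is therefore defined over a finite extension $L$ of $\kappa(s)$. Let $s' \neq s$ be a specialization of $s$. Choose a DVR $O$ with fraction field $L$ which dominates the local ring of $\ol{\{s\}}$ at $s'$. We apply (GS1) to the local ring of $X_O$ at the generic point of the closed fiber, and we restrict the resulting isomorphism to that point.
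\end{proof}

From now on, and until the end of section \ref{section_result}, $X$ is a smooth connected projective complex variety with function field $F$, and $G$ is a reductive complex group. We write $\gamma(E) \in H^1(F,G)$ for the generic class of a $G$--torsor $E$ over $X$.

Let $S$ be a $\CC$--scheme of finite type. We say that a map from $S(\CC)$ to a set is {\it $\sigma$--algebraic} if each of its fibers is a countable union of Zariski closed subsets.

\begin{slemma}\label{lem_sigma}
(1) If $\cE$ is a $G$--torsor over $X \times S$, the map $s \mapsto \gamma(\cE_s)$ is $\sigma$--algebraic.

\smallskip

\noindent (2) Let $c$ be a $\sigma$--algebraic map on $S(\CC)$. Let $f: W \to S(\CC)$ be a holomorphic map from a connected complex manifold, such that $c \circ f$ is constant. Then the Zariski closure of $f(W)$ is irreducible and $c$ is constant on it.

\smallskip

\noindent (3) If $S$ is irreducible, a $\sigma$--algebraic map which takes finitely many values on a non-meagre subset of $S(\CC)$ is constant.
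\end{slemma}

\begin{proof}
(1) Fix $s_0 \in S(\CC)$. The objects $X$, $G$, $S$, $\cE$, $s_0$ are defined over a countable algebraically closed subfield of $\CC$; let $S_0$ be the model of $S$. We apply Lemma \ref{lem_spec} to the models of $\cE$ and of $\cE_{s_0} \times S$. It shows that the fiber through $s_0$ is the preimage of a subset of $S_0$ which is stable under specialization. Since $S_0$ has countably many points, this subset is a countable union of closed subsets.

\smallskip

\noindent (2) A proper closed analytic subset of $W$ is nowhere dense. By Baire's theorem, if $f(W)$ lies in a countable union of Zariski closed subsets, it lies in one of them. Both assertions follow.

\smallskip

\noindent (3) A proper Zariski closed subset of $S(\CC)$ is nowhere dense. Hence one of the countably many closed subsets involved is equal to $S$.
\end{proof}

\section{Moduli space of Higgs torsors}\label{section_moduli}

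\subsection{Setting}
We fix a point $o \in X(\CC)$ and a faithful representation $G \subset \GL(V)$ of dimension $n$. We put $\pi_1=\pi_1(X(\CC),o)$. A {\it Higgs torsor} is a pair $(E,\theta)$, where $E$ is a $G$--torsor over $X$ and $\theta \in H^0(X,\ad(E) \otimes \Omega^1_X)$ satisfies $[\theta,\theta]=0$. Thus local vector fields $u$ act on $\cV=E \wedge^G V$ by commuting endomorphisms $\theta(u)$. The pair is of {\it semiharmonic type} if the rational characteristic classes of $E$ vanish and the Higgs bundle $(\cV,\theta)$ is semistable. We need the following results of Simpson.

\smallskip

\noindent (M1) The Higgs torsors of semiharmonic type with a frame at $o$ have a fine moduli scheme $\bR$ of finite type. It is a closed subscheme of the corresponding scheme for $\GL(V)$. The action of $G$ has a good quotient $q:\bR \to \bM$, and $\bM$ is quasi-projective \cite[\S 9]{S3}. A holomorphic family parametrized by a complex manifold defines a holomorphic map to $\bR(\CC)$, since this holds for $\GL(V)$ \cite[\S 5]{S2}.

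\smallskip

\noindent (M2) The Jordan--H\"older graded object $\gr(\cV,\theta)$ is locally free \cite[th.\ 2]{S1}. Up to isomorphism it depends only on the image of $(E,\theta)$ in $\bM$ \cite[\S 6]{S3}.

\smallskip

\noindent (M3) The characteristic polynomial of $\theta$ acting on $\cV$ defines a proper morphism
$$
h: \bM \to \bH= \bigoplus_{i=1}^n H^0(X,\Sym^i \Omega^1_X)
$$
\cite[th.\ 6.11 and \S 9]{S3}. The group $\GG_m$ acts on $\bM$ by $t\cdot(E,\theta)=(E,t\theta)$. The map $h$ is equivariant, with weights $1,\dots,n$ on $\bH$.

\smallskip

\noindent (M4) The space $\bM(\CC)$ is homeomorphic to the space of complex points of the affine scheme $\bM_B=\Hom(\pi_1,G)/\!\!/G$. For a smooth projective family with connected fibers over a smooth complex variety $S$, there is a relative moduli space, and it is a topologically locally trivial fibration over $S(\CC)$ \cite[th.\ 9.11 and lemma 9.14]{S3}.

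\smallskip

\noindent (M5) The framed $G$--torsors with an integrable $\lambda$--connection, of semiharmonic type if $\lambda=0$, have a fine moduli scheme $\bR_{Hod} \to \mathbf{A}^1$ of finite type. Its fiber at $0$ is $\bR$. Monodromy identifies its fiber $\bR_{DR}$ at $1$ analytically with $\Hom(\pi_1,G)$. The action of $G$ has a good quotient $\bM_{Hod}$. The group $\GG_m$ acts by rescaling the $\lambda$--connection, and $\lim_{t \to 0} t \cdot z$ exists for every $z \in \bM_{Hod}(\CC)$ \cite[\S\S 2, 4, 10]{S4}.

\subsection{The generic class as a function on the moduli space}

\begin{slemma}\label{lem_descent}
(1) The map $(E,\theta) \mapsto \gamma(E)$ on $\bR(\CC)$ descends to a $\GG_m$--invariant $\sigma$--algebraic map $\gamma: \bM(\CC) \to H^1(F,G)$.

\smallskip

\noindent (2) For each $\rho \in \Hom(\pi_1,G)$, the class $\gamma(E_\rho)$ belongs to $\gamma(\bM(\CC))$.
\end{slemma}

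\begin{proof}
(1) By Lemma \ref{lem_sigma}, $\gamma$ is constant on the closure of each $G$--orbit in $\bR$. Each fiber of $q$ contains a unique closed orbit, so $\gamma$ descends. It is clearly $\GG_m$--invariant. Let $Y \subset \bR$ be a closed irreducible subset on which $\gamma$ is constant. By Lemma \ref{lem_sigma}.(2), $\gamma$ is constant on $\ol{G \cdot Y}$. The image of this set is closed because $q$ is a good quotient. Hence $\gamma$ is $\sigma$--algebraic on $\bM$.

\smallskip

\noindent (2) Let $Y \subset \bR_{Hod}$ be the closure of the $(G \times \GG_m)$--orbit of the point defined by $\rho$. The underlying torsor does not change along the orbit, so $\gamma$ is constant on $Y$. The image of $Y$ in $\bM_{Hod}$ is closed, so it contains the limit provided by (M5). This limit lies over $0 \in \mathbf{A}^1$. Therefore $Y$ meets $\bR$.
\end{proof}

\subsection{Complete subvarieties}

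\begin{slemma}\label{lem_half}
Let $Z$ be an irreducible component of $\bM$ and let $Y \subset Z$ be a complete subvariety. Then $2 \dim Y \leq \dim Z$.
\end{slemma}

\begin{proof}
By (M4) and Lemma \ref{lem_top}, $Z(\CC)$ is homeomorphic to an irreducible component of $\bM_B(\CC)$. The latter is an affine variety of dimension $\dim Z$. Hence $H^i(Z(\CC),\QQ)=0$ for $i > \dim Z$, by Artin's vanishing theorem \cite[XIV.3.2]{SGA4} and the comparison theorem. On the other hand, if $\eta$ is an ample class on $Z$, then $\eta^{\dim Y}$ has nonzero restriction to $Y$.
\end{proof}

\section{Twisting along the spectral variety}\label{section_twist}

\subsection{Admissible functions}\label{subsec_adm}
Let $(E,\theta)$ be a Higgs torsor of semiharmonic type, with image $b \in \bH$. Through $\theta$, the bundle $\cV$ is a coherent sheaf on $T^*X$. Its reduced support is the {\it spectral variety} $\Sigma=\Sigma_b$. The projection $\pi: \Sigma \to X$ is finite, and the fiber $\Sigma_x \subset T^*_xX$ is the set of joint eigenvalues of $\theta$ on $\cV_x$. These are the roots of the characteristic polynomial, so $\Sigma$ depends only on $b$. We make no assumption on the singularities of $\Sigma$ or on the multiplicities of the eigenvalues.

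Let $X^\circ \subset X$ be a dense Zariski open subset over which $\pi$ is \'etale, say of degree $r$. Choose a connected Galois \'etale cover of $X^\circ$ which splits $\pi$. Let $\Gamma$ be its group and let $p: Y \to X$ be the normalization of $X$ in it. The $r$ sheets extend to $X$--morphisms $\sigma_1,\dots,\sigma_r: Y \to \Sigma$, which are permuted by $\Gamma$. They correspond to distinct sections $\lambda_1,\dots,\lambda_r$ of $p^*\Omega^1_X$. We put
$$
\Lambda= \ZZ \lambda_1+ \dots + \ZZ\lambda_r \subset H^0(Y,p^*\Omega^1_X).
$$
This is a $\Gamma$--lattice. A {\it relation} is an element $(n_i) \in \ZZ^r$ such that $\sum n_i\lambda_i=0$.

Let $W \subset X(\CC)$ be open. A continuous function $\psi: \pi^{-1}(W) \to \CC$ is {\it admissible} if
$$
\sum_i n_i \, \psi \circ \sigma_i=0 \quad \text{on } p^{-1}(W), \quad \text{for every relation } (n_i).
$$
This notion does not depend on the choice of $X^\circ$ and $Y$. The admissible locally constant functions form a sheaf $\cA=\cA_b$ of complex vector spaces on $X(\CC)$. It is stable under complex conjugation.

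Let $m$ be a locally constant function on $\pi^{-1}(W)$. We denote by $m(\theta)$ the endomorphism of $\cV_{\mid W}$ which acts by $m(a)$ on the generalized eigenspace attached to $a \in \Sigma_x$, for all $x \in W$. It is a section of the sheaf of $\cO_X^{an}$--algebras generated by the $\theta(u)$. Indeed the stalk of this sheaf at $x$ is finite over the henselian ring $\cO^{an}_{X,x}$. It is thus a product of local rings indexed by $\Sigma_x$, and the germ of $m(\theta)$ is a linear combination of its idempotents. In particular $m(\theta)$ is holomorphic, commutes with $\theta$, and preserves every $\theta$--stable coherent subsheaf of $\cV$.

Let $T$ be the $X^\circ$--torus with character lattice $\Lambda$. It acts on $\cV_{\mid X^\circ}$: after pull-back by $p$, it acts on the generalized eigenspace of $\lambda_i$ through the character $\lambda_i$.

\begin{slemma}\label{lem_torus}
(1) The torus $T$ acts through $\Aut(E)_{\mid X^\circ} \subset \GL(\cV)_{\mid X^\circ}$.

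\smallskip

\noindent (2) If $\beta \in \cA(W)$, then $e^\beta(\theta)$ is a holomorphic automorphism of $(E,\theta)_{\mid W}$.
\end{slemma}

\begin{proof}
(1) Consider the pairs $(y,u)$ with $y \in p^{-1}(X^\circ)$ and $u \in T_{p(y)}X$. Outside of a meagre set of pairs, the numbers $\lambda_i(u)$ satisfy no $\ZZ$--linear relation other than those of the $\lambda_i$. Take such a pair and put $x=p(y)$. The semisimple part $s$ of $\theta(u)$ lies in the Lie algebra of $\Aut(E)_x$. The smallest algebraic subgroup of $\GL(\cV_x)$ whose Lie algebra contains $s$ is the torus cut out by the relations among the eigenvalues of $s$ \cite[\S 7.3]{Bo}. This torus is $T_x$. Thus $T_x \subset \Aut(E)_x$ for a dense set of points $x$, and (1) follows.

\smallskip

\noindent (2) Since $\beta$ is admissible, $e^\beta(\theta)$ is a section of $T$ over $W \cap X^\circ$. This set is dense in $W$, and $\Aut(E)$ is closed in $\GL(\cV)$.
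\end{proof}

\subsection{The twisted torsors}
Let $\beta=(\beta_{jk})$ be a \v{C}ech $1$--cocycle with values in $\cA$, for an open cover $(W_j)$ of $X(\CC)$. We glue the $(E,\theta)_{\mid W_j}$ by means of the automorphisms $e^{\beta_{jk}}(\theta)$. This gives a Higgs torsor $(E^\beta,\theta)$, which is algebraic by GAGA. We denote its vector bundle by $\cV^\beta$.

\begin{slemma}\label{lem_twist}
The Higgs torsor $(E^\beta,\theta)$ is of semiharmonic type and has image $b$ in $\bH$. Moreover $\gr(\cV^\beta)\cong(\gr \cV)^\beta$.
\end{slemma}

\begin{proof}
The characteristic polynomial is computed locally, so it does not change. The torsors $E^{t\beta}$, $t \in \CC$, form a holomorphic family, so the characteristic classes do not change either. The same gluing applies to every $\theta$--stable coherent subsheaf $\cW \subset \cV$. The map $\cW \mapsto \cW^\beta$ is an increasing bijection onto the set of $\theta$--stable coherent subsheaves of $\cV^\beta$; its inverse is the twist by $-\beta$. It preserves Hilbert polynomials, because the $\cW^{t\beta}$ form a flat family. Hence it preserves semistability and Jordan--H\"older filtrations.
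\end{proof}

\begin{sproposition}\label{prop_generic}
We have $\gamma(E^\beta)=\gamma(E)$.
\end{sproposition}

\begin{proof}
By admissibility, $\lambda_i \mapsto \exp(\beta_{jk} \circ \sigma_i)$ defines a locally constant $\Gamma$--equivariant map from $p^{-1}(W_j \cap W_k)$ to the torus $T_0=\Hom(\Lambda,\GG_m)$. These maps define a $\Gamma$--equivariant holomorphic $T_0$--torsor over $Y$. Since $Y$ is projective, this torsor and its equivariant structure are algebraic. Let $\cL_i$ be the line bundle on $Y$ attached to the character $\lambda_i$. By Galois descent over $X^\circ$ we get an algebraic $T$--torsor $P^\beta$. By construction there is a holomorphic isomorphism of $G$--torsors
$$
\iota: P^\beta \wedge^T E_{\mid X^\circ} \longrightarrow E^\beta_{\mid X^\circ}.
$$

\begin{sclaim}
The isomorphism $\iota$ is algebraic.
\end{sclaim}

Let $\cV_i \subset p^*\cV$ be the saturated coherent subsheaf whose generic fiber is the generalized eigenspace of $\lambda_i$. The automorphism $e^{\beta_{jk}}(\theta)$ acts on $\cV_i$ by the scalar $\exp(\beta_{jk}\circ \sigma_i)$, since it does so on a dense open subset. The inclusions therefore glue to a holomorphic map
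$$
\bigoplus_i \cV_i \otimes \cL_i \longrightarrow p^*\cV^\beta
$$
over the whole of $Y$. This map is algebraic by GAGA. Over $X^\circ$ it is the pull-back of the map of vector bundles induced by $\iota$, which is then algebraic as well. Finally the scheme of isomorphisms between two $G$--torsors is closed in the scheme of isomorphisms between their vector bundles. The Claim follows.

\smallskip

Thus $\gamma(E^\beta)$ is the twist of $\gamma(E)$ by the class $[P^\beta] \in H^1(F,T)$. The map $\beta \mapsto [P^\beta]$ is a homomorphism from the group of cocycles, which is divisible. The group $H^1(F,T)$ is killed by the order of $\Gamma$. Hence $[P^\beta]=0$.
\end{proof}

\subsection{Separating the twists}
Let $\nu: \wt\Sigma \to \Sigma$ be a morphism from a smooth projective variety, not necessarily connected. Pulling back cocycles gives a linear map
$$
\nu^\sharp: H^1(X(\CC),\cA) \longrightarrow H^1(\wt\Sigma(\CC),\CC) \longrightarrow H^1(\wt\Sigma,\cO).
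$$

\begin{sproposition}\label{prop_orbit}
Let $z \in \bM(\CC)$ be the image of $(E,\theta)$, and assume that $\nu^\sharp$ has rank at least $e$. Then there is a complete irreducible subvariety $A_z \subset h^{-1}(b)$ of dimension at least $e$, which contains $z$ and on which $\gamma$ is constant.
\end{sproposition}

\begin{proof}
Choose an open cover and a vector space $Q$ of cocycles, of dimension $e$, on which $\nu^\sharp$ is injective. The $(E^\beta,\theta)$, $\beta \in Q$, form a holomorphic family, which can be framed at $o$. We get a holomorphic map $f: Q \to \bM(\CC)$ with $f(0)=z$. Let $A_z$ be the Zariski closure of its image. It lies in $h^{-1}(b)$ by Lemma \ref{lem_twist}, so it is complete by (M3). By Proposition \ref{prop_generic} and Lemma \ref{lem_sigma}.(2), it is irreducible and $\gamma$ is constant on it. To bound its dimension it is enough to show that the fibers of $f$ are countable.

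Put $\cU=\gr \cV$; this Higgs bundle has spectral variety $\Sigma$. The morphism $\nu$ defines a section $\lambda$ of $(\pi\nu)^*\Omega^1_X$. Let $\cU_\lambda \subset (\pi\nu)^*\cU$ be the subsheaf killed by all products of $n$ operators $\theta(u)-\lambda(u)$. It is torsion free, of positive rank on each component of $\wt\Sigma$, and $m(\theta)$ acts on it by $m \circ \nu$. Hence
$$
(\cU^\beta)_\lambda \cong \cU_\lambda \otimes \cL^\beta,
$$
where $\cL^\beta$ is the line bundle with class $\exp(\nu^\sharp \beta)$.

Suppose that $f(\beta)=f(\beta')$. By (M2) and Lemma \ref{lem_twist}, the Higgs bundles $\cU^\beta$ and $\cU^{\beta'}$ are isomorphic. So $\cU_\lambda \otimes \cL^\beta \cong \cU_\lambda \otimes \cL^{\beta'}$. Taking determinants, we see that $\cL^{\beta-\beta'}$ has finite order. Thus $\nu^\sharp(\beta-\beta')$ lies in the image of $H^1(\wt\Sigma(\CC),2\pi i\, \QQ)$, which is countable.
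\end{proof}

\section{Cocycles from deformations of the spectral variety}\label{section_cocycles}

\begin{sproposition}\label{prop_cocycles}
Let $B \subset h(\bM)$ be a closed irreducible subvariety of dimension $e$. For every $b \in B(\CC)$ outside of a meagre subset, there is a morphism $\nu:\wt\Sigma \to \Sigma_b$ from a smooth projective variety such that $\nu^\sharp: H^1(X(\CC),\cA_b) \to H^1(\wt\Sigma,\cO)$ has rank at least $e$.
\end{sproposition}

\begin{proof}
\noindent{\it Step 1: choice of $b$ and $\nu$.}
The $\Sigma_b$ are the fibers of a reduced closed subscheme $\bS \subset T^*X \times B$, which is finite over $X \times B$. Let $\wt\bS \to \bS$ be the disjoint union of projective resolutions of its irreducible components. Let $\bD \to \wt\bS \times_\bS \wt\bS$ be obtained in the same way. We replace $B$ by a smooth dense Zariski open subset over which $\wt\bS$ and $\bD$ are smooth. Shrinking again, we can find $x_0 \in X(\CC)$ and a Zariski neighborhood of $\{x_0\} \times B$ in $X \times B$ over which $\bS$ is \'etale and $\wt\bS \to \bS$ is an isomorphism.

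We cover $B(\CC)$ by countably many small polydiscs, and we work with one of them, say $\Delta$. There is a polydisc $W_0$ around $x_0$ such that, over $W_0 \times \Delta$, the space $\bS$ is the disjoint union of $r$ graphs. They correspond to $1$--forms $\lambda_1(b),\dots,\lambda_r(b)$ on $W_0$, which depend holomorphically on $b \in \Delta$. Over $W_0$, the characteristic polynomial represented by $b$ is
\begin{equation}\label{eq_char}
\prod_{i=1}^r \bigl(\tau-\lambda_i(b)\bigr)^{m_i},
\end{equation}
with multiplicities $m_i$ independent of $b$. For $(n_i) \in \ZZ^r$, the condition $\sum n_i\lambda_i(b)=0$ defines a closed analytic subset of $\Delta$. We take $b$ outside of all those subsets which are different from $\Delta$. Then every relation which holds at $b$ holds on the whole of $\Delta$.

We put $\Sigma=\Sigma_b$ and $\wt\Sigma=\wt\bS_b$, and we let $\nu: \wt\Sigma \to \Sigma$ be the natural surjection. We use the notation of \S \ref{subsec_adm}, with an open subset $X^\circ$ which contains $x_0$ and over which $\nu$ is an isomorphism.

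\smallskip

\noindent{\it Step 2: holomorphic forms.}
Let $\mathbf{Y} \to B$ be smooth and projective, and let $\mathbf{Y} \to T^*X$ be a morphism. Denote by $\alpha$ the pull-back to $\mathbf{Y}$ of the tautological $1$--form of $T^*X$. Holomorphic forms on a smooth projective variety are closed, so $d\alpha$ restricts to zero on $\mathbf{Y}_b$. Let $v \in T_bB$. At a point of $\mathbf{Y}_b$, choose a tangent vector $\wt v$ of $\mathbf{Y}$ which lifts $v$, and put
$$
\omega_v(u)= d\alpha(\wt v,u) \qquad \text{for $u$ tangent to $\mathbf{Y}_b$.}
$$
This does not depend on the lift. We obtain a holomorphic, hence closed, $1$--form $\omega_v$ on $\mathbf{Y}_b$. It is linear in $v$, and compatible with pull-back by morphisms over $T^*X \times B$.

We apply this to $\wt\bS$ and get forms $\omega_v$ on $\wt\Sigma$. On the $i$--th sheet over $W_0$, the form $\omega_v$ is the derivative $\partial_v\lambda_i$. This has the following consequences.

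\smallskip

(a) The map $v \mapsto \omega_v$ is injective. Indeed if $\omega_v=0$, the derivative of \eqref{eq_char} along $v$ vanishes. This says that $v$, seen as an element of the vector space $\bH$, vanishes on $W_0$. So $v=0$.

\smallskip

(b) For each relation $(n_i)$, we have $\sum n_i\, \sigma_i^*\omega_v=0$ on $p^{-1}(X^\circ)$. Near a point above $x_0$ this follows from the choice of $b$, and $p^{-1}(X^\circ)$ is connected.

\smallskip

\noindent Applying the compatibility to the two projections $\bD \to \wt\bS$, we get:

\smallskip

(c) The two pull-backs of $\omega_v$ to $\bD_b$ are equal.

\smallskip

\noindent{\it Step 3: local primitives.}

\begin{sclaim}\label{claim_prim}
Every $x \in X(\CC)$ has a neighborhood $W$ with an admissible function $\psi$ on $\pi^{-1}(W)$, such that $\psi \circ \nu$ is a holomorphic primitive of $\omega_v$.
\end{sclaim}

Let $\varphi_1$, $\varphi_2$ be primitives of $\omega_v$ on two open subsets of $\wt\Sigma$. Consider the function $\varphi_1 \circ pr_1-\varphi_2 \circ pr_2$ on the corresponding open subset of $\wt\Sigma \times_\Sigma \wt\Sigma$. By (c), its pull-back to $\bD_b$ is locally constant. The map $\bD_b \to \wt\Sigma \times_\Sigma \wt\Sigma$ is proper and surjective, so
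\begin{equation}\label{eq_loc}
\varphi_1 \circ pr_1-\varphi_2 \circ pr_2 \quad \text{is locally constant.}
\end{equation}
Fixing the second variable, we see that local primitives are locally constant on the fibers of $\nu$.

The compact set $C=(\pi\nu)^{-1}(x)$ is a finite disjoint union of such fibers. At each point of $C$, take the germ of primitive which vanishes at that point. It vanishes at the nearby points of $C$. These germs therefore glue to a primitive $\varphi$ on a neighborhood of $C$, with $\varphi_{\mid C}=0$. The function $\varphi \circ pr_1-\varphi \circ pr_2$ vanishes above $x$. By \eqref{eq_loc} and properness, it is defined and vanishes above a neighborhood $W$ of $x$. Hence $\varphi=\psi \circ \nu$, for a continuous function $\psi$ on $\pi^{-1}(W)$ which vanishes on $\Sigma_x$.

Let $(n_i)$ be a relation. The function $\sum n_i\, \psi \circ \sigma_i$ is continuous on $p^{-1}(W)$. By (b), it is locally constant on $p^{-1}(W \cap X^\circ)$. Since $Y$ is normal, a nowhere dense analytic subset does not disconnect any connected open subset of $Y(\CC)$. So our function is locally constant on $p^{-1}(W)$. It vanishes on $p^{-1}(x)$, hence it vanishes identically after shrinking $W$. As the group of relations is finitely generated, Claim \ref{claim_prim} is proven.

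\smallskip

\noindent{\it Step 4: conclusion.}
We cover $X(\CC)$ by open subsets $W_j$ with functions $\psi_j$ as in the Claim. The differences $\beta_{jk}=\psi_j-\psi_k$ are admissible. They are locally constant because their pull-backs by $\nu$ are. They form a cocycle $\beta$ with values in $\cA$, whose image in $H^1(\wt\Sigma(\CC),\CC)$ is the class of $\omega_v$, up to sign. The conjugate cocycle $\ol\beta$ has values in $\cA$ as well, and it gives the class of $\ol{\omega_v}$. By Hodge theory, the antiholomorphic $1$--forms map isomorphically onto $H^1(\wt\Sigma,\cO)$. In view of (a), the image of $\nu^\sharp$ has dimension at least $e$.
\end{proof}

\section{Proof of the main result}\label{section_result}

We first prove the analogue of Theorem \ref{thm_main} for Higgs torsors.

\begin{stheorem}\label{thm_higgs}
The map $\gamma: \bM(\CC) \to H^1(F,G)$ is constant on each connected component of $\bM$.
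\end{stheorem}

\begin{proof}
It is enough to show that $\gamma$ is constant on each irreducible component $Z$. The image $B=h(Z)$ is closed in $\bH$. We put $d=\dim Z$ and $e=\dim B$. The fibers of $Z \to B$ are complete and have dimension at least $d-e$. Lemma \ref{lem_half} gives $d-e \leq d/2$, that is,
$$
e \geq d/2 .
$$
If $e=0$, then $Z$ is a point. We assume that $e>0$.

Let $Z' \subset Z(\CC)$ be the set of points $z$ such that $z$ lies on no other component of $\bM$, and such that $b=h(z)$ is nonzero and satisfies the conclusion of Proposition \ref{prop_cocycles}. The map $Z \to B$ is a submersion on a dense Zariski open subset, so the complement of $Z'$ is meagre.

Let $z \in Z'$. Proposition \ref{prop_orbit} provides a complete irreducible subvariety $A_z \subset h^{-1}(b)$ through $z$, of dimension at least $e$, on which $\gamma$ is constant. It is contained in $Z$, by the choice of $z$. Using Lemma \ref{lem_half} again, we get
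\begin{equation}\label{eq_dim}
\dim A_z=e=d/2 .
\end{equation}

The component $Z$ is $\GG_m$--stable. Let $C_z \subset Z$ be the Zariski closure of $\GG_m \cdot A_z$. By Lemma \ref{lem_sigma}.(2), $C_z$ is irreducible and $\gamma$ is constant on it. Since $b \neq 0$, it has dimension $e+1$. Since $h$ is proper, it maps onto the curve $\ol{\GG_m \cdot b}$, which contains $0$. Hence $C_z \cap h^{-1}(0)$ is nonempty, of dimension at least $e$.

The variety $Z_0=Z \cap h^{-1}(0)$ is complete, so it has dimension at most $e$ by Lemma \ref{lem_half}. It follows that $C_z$ contains an irreducible component of $Z_0$. Choose one point on each irreducible component of $Z_0$. We have shown that $\gamma(z)$ is the value of $\gamma$ at one of these points. Thus $\gamma$ takes finitely many values on $Z'$, and it is constant on $Z$ by Lemma \ref{lem_sigma}.(3).
\end{proof}

\begin{sremark}{\rm
The equality $d=2e$ is what one expects from the hyperk\"ahler structure of $\bM$ \cite{Fu}. The point of \eqref{eq_dim} is that the twists of section \ref{section_twist} are Zariski dense in a component of the fiber, even if the general Higgs field of $Z$ has a nonabelian centralizer.
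}
\end{sremark}

\begin{proof}[Proof of Theorem \ref{thm_main}]
The set $\gamma(\bM(\CC))$ is finite by Theorem \ref{thm_higgs}. By Lemma \ref{lem_descent}.(2), the generic class takes finitely many values on $\bR_{DR}(\CC)$. By Lemma \ref{lem_sigma}, it is constant on each irreducible component of $\bR_{DR}$, hence on each connected component. These correspond to the connected components of $\Hom(\pi_1,G)$. Thus $E_\rho$ and $E_{\rho'}$ are generically isomorphic. By (GS2), they are isomorphic over each local ring of $X$.
\end{proof}

\begin{scorollary}\label{cor_finite}
Up to Zariski local isomorphism, there are only finitely many $G$--torsors over $X$ which admit an integrable connection. Each class contains a torsor which comes from a complex variation of Hodge structure.
\end{scorollary}

\begin{proof}
The variety $\Hom(\pi_1,G)$ has finitely many connected components. Each of them contains the monodromy of a variation of Hodge structure \cite[th.\ 3]{S1}.
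\end{proof}

\begin{sremark}{\rm
In Theorem \ref{thm_main} it is not enough to assume that $E_\rho$ and $E_{\rho'}$ are topologically isomorphic. Let $X=C_1 \times C_2 \times C_3$ be a product of elliptic curves with algebraically independent $j$--invariants. Nonzero classes $f_i \in H^1(C_i,\ZZ/2\ZZ)$ define a representation $\rho: \pi_1 \to (\ZZ/2\ZZ)^3 \subset G_2$, where we use the nontoral subgroup. Topologically, $E_\rho$ is pulled back from a real torus of dimension $3$, so it is trivial. But the invariant of the associated octonion algebra is $f_1 \cup f_2 \cup f_3$, and this class is nonzero in $H^3(F,\ZZ/2\ZZ)$ by a theorem of Gabber \cite[appendix]{CT}.
}
\end{sremark}

\section{Extension to the relative case}\label{section_rel}

\subsection{Residue characteristic zero}

\begin{proof}[Proof of Theorem \ref{thm_rel}]
Let $R \to \Omega$ be a homomorphism to an algebraically closed field. We show that $E$ and $E'$ are generically isomorphic on $X_\Omega$. Replacing $R$ by its image, we can assume that $R \subset \Omega$.

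The objects $X$, $G$, $E$, $E'$, and the connections in case (II), descend to a finitely generated $\QQ$--algebra $A \subset R$. Let $\mathfrak p \in \Spec(A)$ be the image of the closed point. The scheme of isomorphisms between two torsors over $X$ is of finite type over the base \cite[lemma 4.2]{GPS}, and so is the scheme of horizontal isomorphisms. Hence the hypotheses hold on the geometric fiber at $\mathfrak p$. In case (I), we localize $A$ so that $E$ and $E'$ are numerically flat on all fibers.

We now choose a smooth connected complex variety $S$ with a dominant morphism to $\Spec(A)$, such that $G_S$ is split, $X_S$ has a section, and some $s_0 \in S(\CC)$ lies over $\mathfrak p$. For this, take a smooth $A$--scheme of finite type with a point over $\mathfrak p$, over which $G$ splits and $X$ has a section. Extend the scalars from $\QQ$ to $\CC$, and resolve an irreducible component through a complex point above $\mathfrak p$. Since $A$ is countable, some $s_1 \in S(\CC)$ lies over the generic point of $\Spec(A)$.

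\smallskip

\noindent{\it Case (I).} The Higgs torsors $(E,0)$ and $(E',0)$ define two continuous sections of the relative moduli space over $S(\CC)$. By (M4) this space is a locally trivial fibration, and its fiber has finitely many connected components. So the set of points at which the two sections lie in the same component of the fiber is open and closed. It contains $s_0$, hence $s_1$. By Theorem \ref{thm_higgs}, $E_{s_1}$ and $E'_{s_1}$ are generically isomorphic.

\smallskip

\noindent{\it Case (II).} Locally on $S(\CC)$, the monodromy representations of $E_s$ and $E'_s$ vary continuously in a fixed space $\Hom(\pi_1,G)$. The set of points at which they lie in the same connected component is open and closed, and it contains $s_0$. Theorem \ref{thm_main} gives the same conclusion at $s_1$.

\smallskip

By Lemma \ref{lem_spec}, $E$ and $E'$ are generically isomorphic on $X_\Omega$. By (GS2), they are Zariski locally isomorphic on $X_\Omega$.

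Suppose finally that $R$ is a henselian DVR. By what precedes, the torsors are generically isomorphic on $X_{R'}$ for some finite extension $R'$. This scheme is regular and defined over $\QQ$, so (GS2) applies again.
\end{proof}

In the next statement no semistability is required.

\begin{scorollary}\label{cor_family}
Let $S$ be an irreducible noetherian $\QQ$--scheme, $X$ a smooth projective $S$--scheme with geometrically connected fibers and $G$ a reductive $S$--group scheme. If a $G$--torsor over $X$ is trivial on one geometric fiber, it is Zariski locally trivial on all geometric fibers.
\end{scorollary}

\begin{proof}
We apply Theorem \ref{thm_rel} to the strict henselization of $S$ at the given point. This settles the geometric generic fiber. We conclude by Lemma \ref{lem_spec} and (GS2).
\end{proof}

\subsection{Almost all residue characteristics}

\begin{proof}[Proof of Theorem \ref{thm_arith}]
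The $A$--stack $\Bun_G$ of $G$--torsors over $X$ is algebraic and locally of finite type, with affine diagonal \cite[prop.\ 4.3]{GPS}. The trivial torsor defines a section $\epsilon: \Spec(A) \to \Bun_G$. Choose an $A$--scheme $U$ of finite type and a smooth morphism $U \to \Bun_G$ whose image contains that of $\epsilon$. Let $\cE$ be the corresponding torsor over $X_U$. The scheme $U^{triv}=U \times_{\Bun_G} \Spec(A)$ is of finite type. Its image in $U$ consists of the points at which $\cE$ is geometrically trivial.

Call a point of $U$ {\it good} if $\cE$ is generically trivial on the geometric fiber at that point. Let $U^{bad}$ be the union of the irreducible components of $U$ whose generic point is not good. By Lemma \ref{lem_spec}, all points outside of $U^{bad}$ are good. By Corollary \ref{cor_family}, the scheme $U^{bad} \times_U U^{triv}$ has no point of characteristic $0$. Being of finite type over $\ZZ$, it becomes empty after inverting some integer $N \geq 1$.

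Let $R$ be as in the statement, with fraction field $K$, and let $E$ be a $G$--torsor over $X_R$ which is trivial on the closed fiber. It defines a morphism $\Spec(R) \to \Bun_G$. The $R$--scheme $U \times_{\Bun_G} \Spec(R)$ is smooth and its closed fiber is nonempty. Choose a point of the closed fiber and a generization of it in the generic fiber. Let $u$, $u'$ be their images in $U$. The point $u$ lies in the image of $U^{triv}$, and $N$ is invertible at $u$. So $u \notin U^{bad}$. As $U^{bad}$ is closed, $u' \notin U^{bad}$, and $u'$ is good.

By Lemma \ref{lem_spec}, $E$ is generically trivial on $X_{\ol K}$, hence on $X_{R'}$ for a finite extension $R'$ of $R$. By (GS3), it is Zariski locally trivial on $X_{R'}$.
\end{proof}

\begin{sremark}{\rm
For smooth curves, it is enough to assume that the torsors are Zariski locally isomorphic on the closed fiber \cite[th.\ 7.2]{GPS}. This refinement fails in higher dimension, even for flat torsors. Let $C_1$, $C_2$ be elliptic curves over $\CC[[t]]$. Assume that the closed fibers are linked by an isogeny of degree $2$, and that the geometric generic fibers are not isogenous. On the points of order $2$ the isogeny has rank one. So it corresponds to a nonzero tensor $f_1 \otimes f_2$ with $f_i \in H^1(C_i,\ZZ/2\ZZ)$. Through $(\ZZ/2\ZZ)^2 \subset \PGL_2$, the pair $(f_1,f_2)$ defines a $\PGL_2$--torsor over $C_1 \times C_2$, whose Brauer class is the image of $f_1 \cup f_2$. This cup product is the class of a divisor on the closed fiber, but not on the geometric generic fiber. The torsor is thus Zariski locally trivial on the first and not on the second.
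}
\end{sremark}

\section{Appendix: irreducible components}\label{section_appendix}

We include a proof of the following standard fact, which is used in Lemma \ref{lem_half}.

\begin{slemma}\label{lem_top}
Let $S$, $S'$ be separated $\CC$--schemes of finite type. A homeomorphism $S(\CC) \to S'(\CC)$ maps each irreducible component onto an irreducible component of the same dimension.
\end{slemma}

\begin{proof}
We can assume that the schemes are reduced. Let $S^* \subset S(\CC)$ be the set of points having an open neighborhood $W$ homeomorphic to some $\mathbb{R}^m$. It contains the smooth locus $S^{sm}$. For such a $W$, every component which meets $W$ has complex dimension $m/2$, since it meets $W \cap S^{sm}$. So $W \setminus S^{sm}$ has topological dimension at most $m-2$, and $W \cap S^{sm}$ is connected \cite[th.\ IV.4]{HW}. Hence $W$ meets only one irreducible component.

It follows that the sets $Z \cap S^*$, for $Z$ running over the irreducible components, are disjoint and open in $S^*$. Each of them is connected and dense in $Z$, because $Z \cap S^{sm}$ is. The irreducible components are therefore the closures of the connected components of the manifold $S^*$. This description, and the dimensions, are topological.
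\end{proof}

\end{document}
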